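# Minimal Models of Regular Schemes in Positive or Mixed Characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the minimal model theorem in arbitrary dimension for semistable projective schemes over an excellent Dedekind ring, provided that the generic fiber is of general type, has a good minimal model, or has non-pseudo-effective canonical divisor. In mixed characteristic with perfect residue fields, regularity may replace semistability. All positive residue characteristics are allowed, and resolution of singularities is not assumed.

## 0. Introduction

Kawamata [K1] constructed minimal models for semistable families of surfaces over a Dedekind ring (see [K2] and [TY] for residue characteristics 2 and 3). For 3-folds of mixed characteristic, semistability was removed in [B1] for residue characteristics greater than 5, where abundance is also known [BBS], and in [XX] for residue characteristic 5. Semistable 4-folds are treated in [HW] for residue characteristics greater than 5, assuming log resolutions.

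Our aim is to remove the restrictions on the dimension and on the residue characteristic. Let $X$ be a strictly semistable projective scheme over an excellent Dedekind ring or, for instance, any regular scheme flat and projective over $\mathbb Z$ or $\mathbb Z_p$. We show that a minimal model program with scaling can always be run on $X$. It ends with a Mori fiber space if $K_X$ is not pseudo-effective. It ends with a minimal model whose canonical divisor is semiample if the geometric generic fiber is of general type or has a good minimal model (Theorem 6.4). In mixed characteristic the last condition concerns only characteristic 0. According to the recent preprints [O] and [HJL], it holds whenever $K_X$ is pseudo-effective. They are used only in Corollary 6.5.

The proof in [K1] classifies the singularities which occur in the program. We work instead on the original regular scheme and prove the Finite Generation Theorem for its adjoint rings (Theorem 5.3). Contractions and flips follow as in [CL].

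After two estimates in §2, we attach in §3 an order function on divisors to a pair of arcs. Using the lifting theorem of [B1], which rests on Bhatt's vanishing theorem [Bh], we show that a fixed error term can be removed from this function at a cost independent of the arcs (Theorem 3.5). Asymptotic questions are thereby reduced to jets of a fixed order. The order function is modeled on the sum of two filtrations in [XZ], and the repeated use of a lifting theorem is in the spirit of [PS].

Taking the two arcs equal, we obtain a Zariski decomposition in §4. Taking them far apart, we prove in §5 that its positive part is semiample. Here we use the theorems of Keel [Ke], Kollár [Ko1] and Witaszek [W], and a gluing argument like that of [CT].

We do not prove that every sequence of flips terminates. Nor do we extend to higher dimensions the depth conditions and the normality of the fiber components in [K1, 1.1].

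## 1. Preliminaries

**1.1. Assumption.** The following conditions are in force throughout.

1. $\Delta$ is the spectrum of an excellent Dedekind ring, not a field, whose closed points have positive residue characteristic.
2. $X$ is integral, flat and projective over $\Delta$ of relative dimension $d\ge1$, and $B$ is a $\mathbb Q$-divisor with coefficients in $[0,1)$.
3. $X$ is regular and $B$ has simple normal crossing support. The same is true on the geometric generic fiber, and after base change to any complete discrete valuation ring with algebraically closed residue field which dominates a local ring of $\Delta$ with ramification index 1.

Condition (3) holds if $X$ is strictly semistable and $B=0$. If $\Delta$ has generic characteristic 0 and perfect residue fields, it follows from its first sentence.

We write $\eta$ for the generic point of $\Delta$. Bigness and pseudo-effectivity refer to $X_\eta$. Valuations are real and nonnegative on the base ring, and $a(v,T,D)$ denotes the log discrepancy. A section $x$ of a divisor is regarded as a rational function. Thus $v(x)$ is the value of the function, while $\operatorname{div}x$ is the divisor of the section. We use flattening and regular alterations [dJ] freely.

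The letter $V$ denotes a complete discrete valuation ring with uniformizer $\pi$ and uncountable algebraically closed residue field $k$ of characteristic $p>0$.

**1.2. Definition.** A $\mathbb Q$-divisor $L$ on $X$ is *good* if it is big, or if each component of the geometric generic fiber is dominated by a normal projective birational model $W$ with the following property. There is a birational morphism $q:W\to W'$ to a normal projective variety such that
$$L|_W\sim_{\mathbb Q}q^*L'+N_W,$$
with $L'$ semiample and $N_W$ effective and $q$-exceptional.

In particular, $K_X+B$ is good if the geometric generic fiber of $(X,B)$ has a good minimal model.

Let $T$ be normal, integral and projective over a complete Noetherian local ring of positive residue characteristic. For a $\mathbb Q$-divisor $D\ge0$ and a Cartier divisor $M$, let $\mathbf B^0(T,D;M)\subset H^0(T,M)$ be the intersection, over the finite normal covers $g:T'\to T$, of the trace images of
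$$H^0\bigl(T',K_{T'}+\lceil g^*(M-K_T-D)\rceil\bigr).$$
It grows when $D$ decreases. Multiplication by the equation of an effective Cartier divisor $\Gamma$ maps it into $\mathbf B^0(T,D+\Gamma;M+\Gamma)$.

**1.3. Theorem** ([B1, Theorem 7.2 and Corollary 4.13]).

1. *Let $D=S+D'$, where $S$ is a prime divisor not contained in $D'\ge0$. Suppose that $M-K_T-D$ is $\mathbb Q$-Cartier and ample. Then, for $0\le a<1$, each element of $\mathbf B^0(S^\nu,\operatorname{Diff}D';M|_{S^\nu})$ is the restriction of an element of $\mathbf B^0(T,aS+D';M)$. Here $S^\nu$ is the normalization.*
2. *If $T$ is regular, $0\ne h\in\mathbf B^0(T,D;M)$, and $z$ is a point of codimension $c\ge1$, then $\operatorname{ord}_z\operatorname{div}h>\operatorname{ord}_zD-c$.*

In (1), the cited theorem lifts sections to the adjoint module $\mathbf B^0_S$. Covers sufficiently ramified along $S$ show that this module lies in the stated one. For (2), the cited corollary allows alterations in place of finite covers, and we blow up the closure of $z$.

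**1.4. Theorem** ([B2, Theorem B]). *Let $T$ be regular, integral, flat and projective over $V$. There is an effective ample divisor $H$ with the following property. If $\Gamma\ge0$ is a $\mathbb Q$-divisor, $M$ is Cartier, and $M-\Gamma-H$ is nef, then there is an ideal $J$ such that $J\otimes\mathcal O_T(M)$ is globally generated and*
$$v(J)\le v(\Gamma),\qquad \operatorname{ord}_zJ\ge\operatorname{ord}_z\Gamma-\dim T$$
*for all valuations $v$ and closed points $z$.*

Here $J$ is the test ideal of $(T,\Gamma)$. Subadditivity gives $\mathcal O_T(-n\Gamma)\subset J^n$ for divisible $n$. Effective global generation holds with sections in $\mathbf B^0(T,\Gamma;M)$, to which (1.3)(2) applies. In equal characteristic $V$ is $F$-finite, and the same facts are standard (cf. [Mu]).

## 2. Iitaka fibration

Let $L$ be a good effective Cartier divisor, which we may replace by a multiple, and let $A$ be an effective very ample divisor. Set $R_j=H^0(X,jL)$, $R=\bigoplus_{j\ge0}R_jt^j$, and
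$$\sigma_v=\inf\{v(\Gamma):0\le\Gamma\sim_{\mathbb Q}L\},\qquad
\tau_v=v(L)-\sigma_v=\sup_{j>0,\ 0\ne x\in R_j}\frac{-v(x)}j.$$

The field generated by the $R_j$ is algebraically closed in the function field of $X$. By flattening, it has a normal projective model $Z$ with an equidimensional morphism $g:X'\to Z$ from a normal projective modification of $X$. Write $L|_{X'}=g^*D+N'$, with $N'\ge0$ and $D$ as large as possible. We may assume that $D$ is integral. Then $R_j=H^0(Z,jD)$. Since the $R_j$ generate the function field of $Z$, every divisor $H$ on $Z$ satisfies $H^0(Z,cD-H)\ne0$ for some $c$.

**2.1. Lemma.** *There is an effective divisor $\Xi$ on $X$ such that*
$$v(\Gamma)\ge m\sigma_v-\varepsilon v(\Xi)$$
*for every valuation $v$ and every effective $\Gamma\sim_{\mathbb Q}mL+\varepsilon A$ with $m\in\mathbb Q$, $\varepsilon\in\mathbb Q_{\ge0}$.*

*Proof.* We may assume that $m=1$. If $L$ is big, take $\Xi\sim cL-A$. Otherwise $g$ has relative dimension $e>0$. We first find a constant $c$ such that
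$$\Gamma+c\varepsilon L\ge N'\quad\text{on }X'.\tag{2.1.1}$$

A component of $N'$ which dominates $Z$ lies in the fixed part of every $|jL|$ with its full multiplicity. Along it, $N'$ therefore agrees with the divisor $N_W$ of (1.2). Choose an effective Cartier divisor $\Xi_W$ with $-A-\Xi_W$ nef over $W'$. The negativity lemma gives $\Gamma|_W-N_W+\varepsilon\Xi_W\ge0$. This proves (2.1.1) along these components.

Let $w$ be one of the finitely many prime divisors of $Z$ below the other components. Work over $\mathcal O_{Z,w}$ on a regular alteration of $X'$, with fiber components $C_i$ and an ample divisor $H$. The divisor $\Gamma+c\varepsilon L-N'$ has effective horizontal part and is numerically equivalent to $\varepsilon(A+cL)$. Its vertical part $G$ thus satisfies $(G\cdot C_i\cdot H^{e-1})\le O(\varepsilon)$.

The sum of these numbers, weighted by the fiber multiplicities, is zero, so each is $O(\varepsilon)$. By Zariski's lemma, on each connected component of the fiber, $G$ is a multiple of the fiber up to $O(\varepsilon)$. Each connected component surjects onto the fiber of $g$, so it contains a $C_i$ along which $N'$ has order zero. Hence $G\ge-O(\varepsilon)$, and (2.1.1) holds with a larger $c$.

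Write $n\Gamma=\operatorname{div}h$ with $h\in H^0(nL+n\varepsilon A)$. By (2.1.1), $h$ is a section of $ng^*D+n\varepsilon(A+cL)$. Choose a transcendence basis $\zeta_1,\dots,\zeta_e$ over the function field of $Z$, and normalize $Z\times\mathbb P^e$ in the function field of $X$. The generic points of the prime divisors of this normalization lie over the regular locus of $Z$, so the bound on the poles of $h$ holds along them.

It follows that there is a fixed nonzero polynomial $\psi(\zeta)$, of degree at most $c'$ and with coefficients in $R_{c'}$, such that $h\psi^{n\varepsilon}$ is a section there of $n(1+c'\varepsilon)D+nc'\varepsilon H_\infty$. Here $H_\infty$ is the hyperplane at infinity. The coefficients of its minimal polynomial are sections of the multiples of this divisor on $Z\times\mathbb P^e$. Therefore
$$\frac{v(h)}n+\varepsilon v(\psi)\ge-(1+c'\varepsilon)\tau_v+c'\varepsilon\min(0,v(\zeta_1),\dots,v(\zeta_e)).$$
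Take for $\Xi$ the sum of the zeros of $\psi$, of $c'L$, and of $c'$ times the poles of the $\zeta_i$. Q.E.D.

We add $A$ to $\Xi$. Then for $j\in\mathbb Z$, $e\ge0$ and $\tau_v\le\tau\le v(L)$,
$$v(x)\ge-j\tau-e\,v(\Xi)\qquad\text{for }x\in H^0(jL+eA).\tag{2.1.2}$$
For $j\ge0$ this is the lemma. For $j<0$ it follows from $\operatorname{div}x\ge0$.

**2.2. Lemma.** *Let $\Delta=\operatorname{Spec}V$. There is a divisor $\Pi\in|c_1L|$, for some $c_1>0$, with the following property. For every $j\ge1$, every effective $\Gamma\sim_{\mathbb Q}jL$ and every valuation $v$, some $x\in R_{j+c_1}$ satisfies $v(\operatorname{div}x)\le v(\Gamma+\Pi)$.*

*Proof.* Let $Z'\to Z$ be a regular alteration. It is finite and flat over a regular open subset $Z^\circ$ whose complement has codimension at least 2. Extend the pull-back of $D|_{Z^\circ}$ to a divisor $D'$ so large that $R_j\subset H^0(Z',jD')$ for all $j$. Let $H'$ be given by (1.4) for $Z'$.

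Fix a basis $e_i$ of the extension of function fields. There is a divisor $H$ on $Z$ such that, for all $j$, the coordinates of the elements of $H^0(jD'+H')$ lie in $H^0(jD+H)$. Choose $0\ne\phi'\in H^0(c'D-H)$. Write the coefficients of the minimal polynomials of the $e_i$ as $\phi_l/\phi_0$, with all $\phi_l\in R_{c''}$. Then every valuation satisfies
$$\min_{l\ge0}v(\phi_l)\le v(\phi_0e_i).$$

Write $n\Gamma=\operatorname{div}h$ with $h\in R_{nj}$. Restrict $v$ to $Z$ and extend it to $Z'$. By (1.4), some $\sum x_ie_i\in H^0(jD'+H')$ has value at most $v(h)/n$. For suitable $i$ and $l$, the element $x_i\phi'\phi_l\in R_{j+c'+c''}$ then has value at most $v(h)/n+v(\phi'\phi_0)$. Take $c_1=c'+c''$ and $\Pi=\operatorname{div}(\phi'\phi_0)$. Q.E.D.

## 3. Order function

From here through Theorem 5.2, we assume that $\Delta=\operatorname{Spec}V$ and that
$$L/r-(K_X+B)\ \text{ is nef for some rational }r>0.$$
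Put $\deg D=(D\cdot A^{d-1})_{X_\eta}$. We also assume that $\deg L>0$. Otherwise $Z$ is finite over $V$, and $R$ is clearly finitely generated.

For a Cartier divisor $P$, let $Y_P=\operatorname{Spec}\bigoplus_{j\in\mathbb Z}\mathcal O(jP)t^j$. Let $\mathbb P_P=Y_P\cup S_0\cup S_\infty$ be the associated $\mathbb P^1$-bundle, so that $S_\infty\sim S_0+P$. Pull-backs of divisors are denoted by the same letters. Set $\mathfrak S=V[[s]]$, and denote reduction modulo $s$ by a bar.

**3.1. Definition.** A *marked point* $y$ consists of the valuation ring $V'$ of a finite extension $K'$ of the fraction field of $V$, a $K'$-point of $Y_L$, and a presentation $V'=\mathfrak S/(E)$ in which $s$ is a uniformizer. It defines a point of codimension $d+2$ on the regular scheme $Y_L\otimes_V\mathfrak S$. Let $\nu_y(f)$ be the order of vanishing of a section $f$ at this point.

Fix marked points $y,y'$ and an integer $\omega>0$. For a Cartier divisor $D$, put
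$$\mathcal R(D)=\bigoplus_{|j|\le\omega\deg D}H^0(X,D+jL)t^j\otimes_V\mathfrak S.$$
For $0\ne x\in H^0(X,D)$, let $F_0(\operatorname{div}x)$ be the supremum of the $\lambda$ for which there is a finite expression
$$x=\sum_i\bar f_i,\qquad f_i\in\mathcal R(D),\qquad \nu_y(f_i)+\nu_{y'}(f_i)\ge\lambda.$$
The function $F_0$ is nonnegative and superadditive. For an effective $\mathbb Q$-divisor $\Gamma$, define the *order function*
$$F(\Gamma)=\sup_eF_0(e\Gamma)/e\in[0,\infty],$$
where $e\Gamma$ is integral. It is homogeneous, superadditive and monotone.

We shall use two elementary facts.

(3.1.1) Let $M$ be a finite $V$-module of sections regular at $y$, and let $\mathcal K\subset M\otimes\mathfrak S$ be defined by $\nu_y\ge\kappa$. Then $\overline{\mathcal K}\subset M$ has colength at most
$$\ell(\kappa)=\binom{\kappa+d+1}{d+2}.$$
Indeed, $(M\otimes\mathfrak S)/\mathcal K$ is a successive extension of at most $\ell(\kappa)$ copies of $V'$.

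(3.1.2) Let $T\dashrightarrow Y_L$ be a rational map from a regular $V$-scheme, and consider a $V'$-point of $T$ with center $z$ whose generic point maps to $y$. If $\nu_y(f)\ge n$ and the pull-back of $f$ is regular at $(z,s=0)$, then $\bar f$ has order at least $n$ at $z$. Indeed, the graph of this $V'$-point in $T\otimes\mathfrak S$ is regular, so the powers of its ideal are primary.

**3.2. Lemma.** *Let $G,G_1,\dots,G_n$ be $\mathbb Q$-linearly equivalent effective $\mathbb Q$-divisors with $v(G)\ge\min_iv(G_i)$ for all $v$. Then $F(\Gamma+G)\ge\min_iF(\Gamma+G_i)$ for every effective $\Gamma$.*

*Proof.* Take a positive $\lambda$ less than the right side. After scaling, we may assume that $\Gamma,G,G_i$ have equations $\gamma,x,x_i$, that $x$ and the $x_i$ are sections of one line bundle, and that $F_0(\Gamma+G_i)\ge\lambda$. By the valuative criterion, $x$ is integral over the graded algebra $V[x_1,\dots,x_n]$. So $(\gamma x)^e$ is a linear combination of products of $(\gamma x)^a$, with $a$ bounded, and monomials of degree $e-a$ in the $\gamma x_i$. Let $e\to\infty$. Q.E.D.

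For an ample $\mathbb Q$-divisor $C$, put
$$F(\Gamma;C)=\inf\{F(\Gamma+G):0\le G\sim_{\mathbb Q}C\}.$$
By (3.2), this infimum is computed by any family of such $G$ whose supports have no common point.

**3.3. Lemma.** *Given an effective divisor $\Pi$, there is a rational $\theta>0$ such that the following holds for $\Theta=\theta\Pi$ and every ample $\mathbb Q$-divisor $A_1$. There is an ample Cartier divisor $H'$ for which*
$$H=H'-K_X-B-\Theta-A_1$$
*is ample, together with finitely many effective $G_\alpha\sim_{\mathbb Q}H$ and sections $z_\alpha\in\mathbf B^0(X,B+\Theta+G_\alpha;H')$ without common zero.*

*Proof.* At a closed point $q$, choose regular parameters $x_1,\dots,x_{d+1}$. Let the first ones define the components of $B$ through $q$, and let the others be general. The *flag vector* of a divisor consists of its order along $x_1=0$, then the order along $x_2=0$ of the restriction of what remains, and so on.

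The flag vector of $\Pi$ is bounded independently of $q$. Indeed, its first entries, and the divisor which remains on the stratum of $B$, belong to a finite list. The other entries are $0,\dots,0$ and the multiplicity of that divisor at $q$. Choose $\theta$ so that all entries $\beta_i$ of the flag vector of $B+\Theta$ are less than 1 at every $q$.

Let $H_i$ be the prime divisor with local equation $x_i$. For small $\delta>0$ and sufficiently ample $H'$, there is an effective $G'$ missing $q$ such that
$$G=\sum(1-\beta_i-\delta)H_i+G'\sim_{\mathbb Q}H.$$
Put $D_i=B+\Theta+G+\delta(H_1+\dots+H_i)$. Each $H'-K_X-D_i$ is ample. Let $T_i$ be the normalization of the component of $H_1\cap\dots\cap H_i$ through $q$, and let $D^{(i)}$ be the iterated different of $D_i$ on $T_i$. The image of $T_{i+1}$ has coefficient 1 in $D^{(i)}+\delta H_{i+1}|_{T_i}$.

By (1.3)(1), elements of $\mathbf B^0(T_{i+1},D^{(i+1)};H')$ lift to $\mathbf B^0(T_i,D^{(i)};H')$. Starting from a generator on $T_{d+1}=q$, we obtain a section in $\mathbf B^0(X,B+\Theta+G;H')$ which does not vanish at $q$. Finitely many such sections have no common zero. Multiplying them by sections of very ample divisors makes $H'$ the same for all. Q.E.D.

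Put $Z_\alpha=\operatorname{div}z_\alpha$ and $c_0=2d+6$.

**3.4. Lemma.** *In (3.3), suppose that $\deg(K_X+B+A_1)\ge0$. Then every effective Cartier divisor $\Gamma$ satisfies*
$$F(\Gamma+Z_\alpha)\ge F(\Gamma+\Theta+G_\alpha)-c_0.$$

*Proof.* Put $\Gamma'=\Gamma+\Theta+G_\alpha$, and let $x$ be the equation of $\Gamma+Z_\alpha$. Choose $a<1$ so close to 1 that $A_1+(1-a)S_0$ and $A_1+(1-a)(S_0+S_\infty)$ are ample on $\mathbb P_L$. Lift $x$ from $S_\infty$ by (1.3)(1). Since every section of $\Gamma+H'$ on $\mathbb P_L$ comes from $X$, we obtain
$$x\in\mathbf B^0(\mathbb P_L,\ \Gamma'+B+a(S_0+S_\infty);\ \Gamma+H').\tag{3.4.1}$$

Suppose that the equation of $e\Gamma'$ is $\sum\bar f_i$ as in (3.1), with $\nu_y(f_i)+\nu_{y'}(f_i)\ge\lambda$. Introduce a coordinate $u$ on $\mathbb P^1$, and put
$$\mathcal P=(\mathbb P_L\times\mathbb P^1)\otimes\mathfrak S,\qquad f=\sum f_iu^{\nu_y(f_i)}.$$
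As a rational section of $e\Gamma'$, $f$ has order at least $0$ at $(y,u=\infty)$ and at least $\lambda$ at $(y',u=0)$.

Let $U_b=\{u=b\}$ and $S=S_0+S_\infty+U_\infty$. For a large integer $n$, put
$$D=\tfrac1e\operatorname{div}f+nS+B+a(S_0+S_\infty)\ge0,\qquad M=\Gamma+H'+nS.$$
Then
$$M-K_{\mathcal P}-D-U_1\sim_{\mathbb Q}A_1+(1-a)(S_0+S_\infty)+U_\infty$$
is ample. On $\{s=0,u=1\}$, the pair $(D,M)$ restricts to that of (3.4.1) with $n(S_0+S_\infty)$ added to both terms. Applying (1.3)(1) twice, we lift $x$ first to $\{s=0\}$ and then to a section
$$h=\sum h_iu^i\in\mathbf B^0(\mathcal P,D;M).$$
Thus $x=\sum\bar h_i$.

The coefficients of $S_0$ and $S_\infty$ in $D$ are at least $n-\omega\deg\Gamma'\ge n-\omega\deg(\Gamma+H')$. Hence $h_i\in\mathcal R(\Gamma+H')$ by (1.3)(2). The same statement at the two points above, which have codimension $d+3$, gives
$$\nu_y(h_i)-i\ge-(d+3),\qquad \nu_{y'}(h_i)+i\ge\lambda/e-(d+3).$$
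Adding these inequalities proves the lemma. Q.E.D.

**3.5. Theorem.** *Let $\Pi\in|c_1L|$. There is an integer $c>0$, independent of $y$, $y'$ and $\omega$, such that*
$$F(\Gamma_1+c\Gamma+\varepsilon(\Pi+A))\ge F(\Gamma_1+\Pi)-c$$
*for all effective $\mathbb Q$-divisors $\Gamma_1$ and $\Gamma$ with $\Gamma\sim_{\mathbb Q}L$, and all rational $\varepsilon>0$.*

*Proof.* We may assume that $\varepsilon<1$. Take $\theta$ from (3.3), and put
$$\varepsilon'=\varepsilon\theta/2,\qquad A_1=L/r-K_X-B+\varepsilon'A.$$
Then $H'-H\sim_{\mathbb Q}c_2L+\varepsilon'A$, where $c_2=1/r+\theta c_1$.

We first remove the integrality hypothesis of (3.4). For an effective $\mathbb Q$-divisor $\Gamma_3$, consider on $\mathbb Q_{>0}^3$ the function
$$\Psi(w)=F(w_1\Gamma_3+w_2Z_\alpha+w_3\Theta;\ w_3H).$$
By (3.2) it is a minimum of finitely many concave homogeneous functions. If it is infinite somewhere, it is infinite everywhere. Otherwise it extends to a locally Lipschitz concave function on $\mathbb R^3_{>0}$.

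For rational $w$ and sufficiently divisible $n$, (3.4) gives
$$\Psi(nw+(0,1,0))\ge\Psi(nw+(0,0,1))-c_0.$$
Subtracting $\Psi(nw)$ and letting $n\to\infty$, we get $\partial_2^+\Psi(w)\ge\partial_3^+\Psi(w)-c_0$. The one-sided derivatives of a concave function are continuous at every point of differentiability. Hence $(\partial_2-\partial_3)\Psi\ge-c_0$ almost everywhere. In either case, for rational $b,\delta>0$,
$$\Psi(1,b+\delta,\delta)\ge\Psi(1,\delta,b+\delta)-bc_0.$$

Now let $\Gamma_2$ be effective and $C-bH$ ample. For small $\delta$, the divisor $C_1=C-bH-\delta(H+H')$ is ample. Take $\Gamma_3=\Gamma_2+G$ with $0\le G\sim_{\mathbb Q}C_1$, and let $G$ and $\alpha$ vary. By (3.2),
$$F(\Gamma_2+\delta\Theta;\ C+b(H'-H))\ge F(\Gamma_2+(b+\delta)\Theta;\ C)-bc_0.$$
This holds for every $\delta>0$, since we can move part of $\delta\Theta$ into $\Gamma_2$. In particular,
$$F(\Gamma_2+bc_2\Gamma+\delta\Theta;\ C+b\varepsilon'A)\ge F(\Gamma_2+(b+\delta)\Theta;\ C)-bc_0.$$

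Start from $F(\Gamma_1+\Pi;\frac\varepsilon2A)\ge F(\Gamma_1+\Pi)$. Apply the last inequality repeatedly, with a fixed small $b$, until $\Pi$ has been reduced to $\varepsilon\Pi$. The sum of the steps $b$ is less than $1/\theta$, so the coefficient of $A$ stays below $\varepsilon$. Any $c\ge\max(c_0,c_2)/\theta$ has the required property. Q.E.D.

## 4. Zariski decomposition

Take $\Pi$ and $c_1$ from (2.2), and $c$ from (3.5). Fix an integer $\kappa>c+2$, and put
$$\ell=\ell(\kappa),\qquad M=\bigoplus_{j=c_1+1}^{c_1+\ell+1}R_jt^j.$$
Let $\mathcal K^i(y)\subset M\otimes\mathfrak S$ be defined by $\nu_y\ge i$, and put $M(y)=\overline{\mathcal K^\kappa(y)}\subset M$.

In this section marked points are assumed to be ramified, i.e., $\pi\in\mathfrak m_{V'}^2$. We need to know that $M(y)$ depends constructibly on $y$. In mixed characteristic this requires an argument, because our jets include the direction of $\pi$.

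**4.1. Lemma.** *There are a dense open subset $Y^\circ\subset(Y_L)_\eta$ and finitely many integral affine $V$-schemes $T_\alpha$ of finite type, with dominant generically finite rational maps to $Y_L$, having the following property. After a finite extension of $V'$, every marked point $y$ of $Y^\circ$ lifts to a $V'$-point of some $T_\alpha$, in such a way that $M(y)$ depends only on $\alpha$ and the center of the lift.*

*Proof.* Let $T$ be a regular flat $V$-scheme of finite type, with $\pi\in\mathfrak m_q^2$ at all closed points $q$ of its closed fiber. Near this fiber, $T$ is locally a divisor $E=0$ in an affine smooth $V$-scheme. We call the $E$-adic completion $(\mathcal A,E)$ of such a smooth scheme a *frame*.

By smoothness, a $V$-homomorphism from $\mathcal A/(E)$ to the corresponding quotient of another frame, or to $\mathfrak S/(E')$, lifts to $\mathcal A$. In all these rings the distinguished element is a unit times $\pi$ modulo $\mathfrak m^2$, and $\pi\notin\mathfrak m^2$. Hence the lift sends $E$ to a generator of $(E')$ near the closed fiber.

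This also applies to an extension $V'\subset V''$. It lifts to a finite flat map $\mathfrak S\to\mathfrak S$ which sends $s$ into $(s)$ and $E$ to a generator of $(E')$. So $M(y)$ is unchanged by extensions of $V'$.

Suppose that $T=\operatorname{Spec}\mathcal A/(E)$ has a morphism to $Y_L$ on a dense open subset $T^\circ\subset T_\eta$. Its graph in $Y_L\otimes\mathcal A$ has an ideal $I$, locally generated by $E$ and $d+1$ relative coordinates. The sheaves $I^i/I^{i+1}$ are locally free on $T^\circ$, and they commute with the lifts just described.

By induction on $i$, we construct a dense open set $Y^\circ$, finitely many such frames generically finite over $Y_L$, and on each frame elements $f_1,\dots,f_n\in M\otimes\mathcal A$ lying in $I^i$, such that:

1. every marked point of $Y^\circ$ lifts, after extension, to a $V'$-point of one of the $T$ with generic point in $T^\circ$;
2. for each such $V'$-point and each lift $\mathcal A\to\mathfrak S$, the images of the $f_l$ generate $\mathcal K^i(y)$.

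For $i=0$, take a regular alteration of $\mathbb P_L$ on which $\pi$ is a square, cover its closed fiber by frames, and use a basis of $M$.

Given the data for $i$, the $f_l$ define a map $\mathcal O_{T^\circ}^n\to I^i/I^{i+1}$. On a regular alteration of $T$, its generic kernel extends to a subbundle of $\mathcal O^n$. Cover the closed fiber of this alteration by frames $(\mathcal A',E')$ with lifts $\mathcal A\to\mathcal A'$. Shrink the open sets $T^\circ$ so that the map has constant rank, and shrink $Y^\circ$ accordingly.

As new elements take the $E'f_l$ and the $\sum a_lf_l$, where $(a_l)$ runs through lifts of generators of the subbundle. On a $V'$-point, the subbundle pulls back to the kernel of $V'^n\to\mathfrak m_y^i/\mathfrak m_y^{i+1}$. Hence the new elements generate $\mathcal K^{i+1}(y)$.

Finally let $i=\kappa$. For each center $q$, fix coordinates $\widehat{\mathcal A}_q=V[[x_1,\dots,x_m]]$. Every $V'$-point centered at $q$ has a lift which sends all the $x_l$ into $s\mathfrak S$. So $M(y)$ is generated by the values of the $f_l$ at $x_1=\dots=x_m=0$. Q.E.D.

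**4.2. Lemma.** *There are finitely many nonzero rational functions $\phi_l$ on $X$ and an integer $n_0>0$ with the following property. For every divisorial valuation $v$ on an alteration of $X$ with $v(\pi)>0$, the number $\tau_v$ is one of the $v(\phi_l)/n_0$.*

*Proof.* Choose finitely many algebra generators $\beta$ for the coordinate ring of each $T_\alpha$. Each satisfies a nontrivial equation $\sum q_{ij}t^i\beta^j=0$, with rational functions $q_{ij}$ on $X$. Also choose a nonzero polynomial in $t$ which vanishes on $Y_L\setminus Y^\circ$ over a dense open subset of $X$. Consider all monomials $qt^i$ occurring in these expressions. Choose the $\phi_l$ and $n_0$ so that the numbers $v(\phi_l)/n_0$ include all solutions $\tau$ of
$$v(q)+i\tau=v(q')+i'\tau,\qquad i\ne i'.$$

Suppose that $v=\operatorname{ord}_S$, for a prime divisor $S$ on a normal alteration, and that $\tau_v$ is none of these numbers. Put $c'=\ell+1+c$. There is a rational $\tau=a/b\in[\tau_v,v(L)]$, also none of these numbers, with $bc'(\tau-\tau_v)<1/3$. Indeed, take $\tau_v$ itself if it is rational, and a convergent from above otherwise. Choose $0\le\Gamma\sim_{\mathbb Q}L$ with $bc'(v(\Gamma)-\sigma_v)<1/3$.

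Let $\mathcal O$ be the local ring of the alteration at a general closed point of $S$, and let $z$ be an equation of $S$. Choose a ramified $V'$-point of the regular local ring $\mathcal O[z^{1/b}]$, centered at its closed point and not contained in $z=0$. For $u\in V^*$, the equation $t=uz^{a/b}$ defines a marked point $y_u$.

By the choice of $\tau$, the monomials $qt^i$ of least value in any one of our expressions have the same exponent $i$. So $y_u\in Y^\circ$, and the residue of each $\beta$ at a lift of $y_u$ satisfies a nontrivial equation independent of $u$. By (4.1), there are only finitely many modules $M(y_u)$.

These modules form the orbit of $M(y_1)$ under the action $t\mapsto ut$. Thus $M(y_1)$ is preserved by some $u$ whose residue is not a root of unity, and is therefore graded. By (3.1.1), it contains $R_{j+c_1}t^{j+c_1}$ for some $j$ with $1\le j\le\ell+1$.

Take $y=y'=y_1$ and $\omega=\ell$. Then $F(\operatorname{div}x)\ge2\kappa$ for all nonzero $x\in R_{j+c_1}$. Lemmas 2.2 and 3.2 give $F(j\Gamma+\Pi)\ge2\kappa$. Theorem 3.5 then gives
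$$F(c'\Gamma+\varepsilon(\Pi+A))>2$$
for all $\varepsilon>0$. So for some $n$ there is an $f\in\mathcal R(mL+n\varepsilon A)$, where $m=n(c'+\varepsilon c_1)$, such that $\nu_y(f)\ge n$ and $\bar f$ is the equation of $n(c'\Gamma+\varepsilon(\Pi+A))$.

Substitute $t=Uz^{a/b}$. By (2.1.2), the function $z^{n\varepsilon v(\Xi)}t^mf$ is regular on $\operatorname{Spec}\mathcal O[z^{1/b},U^{\pm1}]\otimes\mathfrak S$. At the closed point with $U=1$, its reduction is a unit times a power of $z^{1/b}$. Comparing the exponent with (3.1.2), we find
$$1\le bc'(v(\Gamma)-\sigma_v)+bc'(\tau-\tau_v)+O(\varepsilon).$$
This is false for small $\varepsilon$. Q.E.D.

**4.3. Theorem.** *After replacing $L$ by a multiple, there is a nef and big Cartier divisor $P_1$ on a normal projective birational model $Z_1$ of $Z$ such that $\tau_v=v(P_1)$ for all divisorial valuations $v$. In particular, $R_j=H^0(Z_1,jP_1)$.*

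*Proof.* Take a regular alteration $\tilde X\to X$ on which each $\phi_l/\phi_{l'}$ defines a morphism to $\mathbb P^1$, and on which $L$ and the divisors of the $\phi_l$ are supported on a simple normal crossing divisor. At a closed point $z$, take adapted regular parameters. Let $v_w$, for $w\in\mathbb R_{\ge0}^{d+1}$, be the corresponding monomial valuations.

The functions $v_w(L)$ and $v_w(\phi_l)$ are linear in $w$. Any two of the latter either coincide or differ at every point of the open orthant, since $\phi_l/\phi_{l'}$ or its inverse is regular at $z$. The function $\sigma_{v_w}$ is concave and upper semicontinuous, hence continuous on the closed orthant. By (4.2), it is linear with rational coefficients.

Therefore $N=\sum_S\sigma_{\operatorname{ord}_S}S$ is a $\mathbb Q$-divisor on $\tilde X$. It is contained in every effective $\Gamma\sim_{\mathbb Q}L$ pulled back from $X$, and
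$$\inf_\Gamma\operatorname{ord}_z(\Gamma-N)=0$$
at every closed point. Izumi's inequality gives $\sigma_v=v(N)$ for every divisorial $v$. Put $P=L-N$. Applying (1.4) to the divisors $n(\Gamma-N)$ shows that $nP+H$ is free for all divisible $n$. So $P$ is nef.

Flatten $\tilde X\dashrightarrow Z$ to an equidimensional morphism between normal models, with target $Z_1$. Since $v(P)=\tau_v$ depends only on the restriction of $v$ to $Z$, the divisor $P$ becomes the pull-back of a Weil $\mathbb Q$-divisor $P_1$. Taking the norm of a local equation along a local finite multisection shows that $P_1$ is $\mathbb Q$-Cartier. The remaining assertions follow. Q.E.D.

## 5. Finite generation theorem

Let $\tilde X$ be a regular alteration of $X$ which maps to $Z_1$. Let $P$ be the pull-back of $P_1$, and put $N=L-P$.

On $\mathbb P_P$ and $\mathbb P_{P_1}$, the divisor $\xi=S_\infty$ is nef. A connected complete curve of $\xi$-degree zero which meets the open part $Y_P$, or $Y_{P_1}$, is contained in it, because $S_0\sim\xi-P$. Points and curves below lie in the closed fibers.

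**5.1. Lemma.** *For every $z\in Y_P(k)$ there are a complete subset $\Sigma\subset(Y_P)_k$, an integer $C>0$ and an ample divisor $H$ on $\mathbb P_P$ with the following property. For each $n>0$, the sections of $nC\xi+H$ of order at least $n$ at $z$ have no common zero in $(Y_P)_k\setminus\Sigma$.*

*Proof.* By Fujita vanishing [Kr], there is an effective very ample $H_1$ on $Z_1$ such that $jP_1+H_1$ is free for all $j\ge0$. Choose
$$0\ne\phi\in H^0(c_1P_1-2H_1)\subset R_{c_1},$$
and let $\Pi\in|c_1L|$ be its divisor on $X$. Take $c$ from (3.5) for this $\Pi$. Fix $\kappa>c+2$, and put $\ell=\ell(\kappa)$.

*Step 1.* Choose a $V'$-point of $Y_P$ centered at $z$. We require its generic point to lie over the part of $X_\eta$ where $X\dashrightarrow Z_1$ is defined, and outside $L$, $H_1$, $\Pi$ and $\Xi$. It gives a marked point $y$. Let $z_1\in Y_{P_1}$ be the image of $z$.

Consider the submodule $\mathcal K$ defined by $\nu_y\ge\kappa$ in
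$$H^0(\mathbb P_{P_1},\ell\xi+H_1)\otimes\mathfrak S=\bigoplus_{j=0}^\ell H^0(jP_1+H_1)t^j\otimes\mathfrak S.$$
By (3.1.1), there is a $j$ such that each element of $H^0(jP_1+H_1)t^j$ is the highest term of an element of $\overline{\mathcal K}$. As sections of $j\xi+H_1$, these elements have no common zero on $S_\infty$.

Let $\mathcal W$ be the connected component through $z_1$ of the base locus of $\mathcal K$, and let $W(z)$ be its closed fiber. By the preceding paragraph, the connected complete set $W(z)$ misses $S_\infty$. Hence it lies in $Y_{P_1}$.

Let $\mathfrak b$ be the part of the base ideal supported on $\mathcal W$, and let $E_{\mathfrak b}$ be the divisor it defines on its blow-up. Then $\ell\xi+H_1-E_{\mathfrak b}$ is nef. Indeed, it is free away from the other components of the base locus, and it equals $\ell\xi+H_1$ near them. Adding $\xi+H_1$ makes it ample. So for large $n$, the sections of $n((\ell+1)\xi+2H_1)$ with $\nu_y\ge n\kappa$ have no common zero outside $\mathcal W$.

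*Step 2.* As $z$ varies, the $W(z)$ belong to a bounded family. Thus any two points of one of them are joined in it by a connected curve of degree at most a constant $c_3$, with respect to a fixed polarization.

Let $\Sigma_1$ be the union of $z_1$ and all connected curves through $z_1$ of $\xi$-degree zero and degree at most $2c_3$. It is closed in $\mathbb P_{P_1}$ by the properness of Chow varieties, and it lies in $Y_{P_1}$. Let $\Sigma$ be its inverse image. For $z'\in Y_P(k)\setminus\Sigma$, with marked point $y'$, we have $W(z)\cap W(z')=\emptyset$.

By Step 1, for large $n$ there are then finitely many sections of $n((\ell+1)\xi+2H_1)$ without common zero, each satisfying $\nu_y+\nu_{y'}\ge n\kappa$. The section $1$ is integral over the graded $\mathfrak S$-algebra which they generate. So its $e$-th power is a sum of sections with $\nu_y+\nu_{y'}\ge n\kappa(e-O(1))$. Multiplying by $\phi^{ne}$, we get $F(\Pi)\ge\kappa$ for $\omega=\ell+1$.

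*Step 3.* By (3.5), $F(c\Gamma+\varepsilon(\Pi+A))>2$ for all effective $\Gamma\sim_{\mathbb Q}L$ and $0<\varepsilon<1$. So for some $n$, the equation $x$ of $n(c\Gamma+\varepsilon(\Pi+A))$ can be written as
$$x=\bar f+\bar f',\qquad \nu_y(f)\ge n,\qquad \nu_{y'}(f')\ge n.$$
Here $f,f'\in\mathcal R(mL+n\varepsilon A)$ and $m=n(c+\varepsilon c_1)$. By (2.1.2), they are sections on $\mathbb P_P\otimes\mathfrak S$ of
$$mP+n\varepsilon\Xi+nC_1(S_0+S_\infty),$$
for an integer $C_1\ge c+c_1$ independent of $z'$, $\Gamma$ and $\varepsilon$.

By (3.1.2), $\bar f$ has order at least $n$ at $z$, and $\bar f'$ has order at least $n$ at $z'$. The order of $x$ at $z'$ is $n(c\operatorname{ord}_{z'}(\Gamma-N)+O(\varepsilon))$. Given $0<\delta<1$, choose $\Gamma$ and $\varepsilon<\delta$ so that this is less than $n\delta$. Then $\Gamma_\delta=\frac1n\operatorname{div}\bar f$ satisfies
$$\operatorname{ord}_z\Gamma_\delta\ge1,\qquad \operatorname{ord}_{z'}\Gamma_\delta<\delta,$$
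and $C\xi+\varepsilon\Xi-\Gamma_\delta$ is nef for $C=2C_1$.

Let $H_2$ be given by (1.4) on $\mathbb P_P$. For any $n>0$, apply that theorem to $(n+d+2)\Gamma_\delta$ and $M=(n+d+2)C\xi+2H_2$, with $\delta$ small. We obtain a section of order at least $n$ at $z$ which does not vanish at $z'$. Take $H=(d+2)C\xi+2H_2$. Q.E.D.

**5.2. Theorem.** *The restriction of $P$ to $\tilde X_k$ is semiample.*

*Proof.* We draw two consequences from (5.1).

(a) *Every connected complete curve in $Y_P$ through $z$ lies in $\Sigma$.*

Since $\xi$ is trivial on $Y_P$, the sections in (5.1) restrict there to sections of $H$. Let $G\subset Y_P$ be a complete irreducible curve, and let $G^{(l)}$ be defined by the $l$-th symbolic power of its ideal. The module $H^0(G^{(l)},H)$ has finite length and injects into every stalk. So a section of sufficiently high order at a given point of $G$ vanishes on $G^{(l)}$, and hence has order at least $l$ at every point of $G$. Proceeding along the components of a connected curve, we see that it lies in the base locus for large $n$. This gives (a).

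(b) *If $P$ is not big on a subvariety $T\subset\tilde X_k$, then $Y_P|_T$ is covered by complete curves.*

Put $e=\dim T+1$. On $\mathbb P_P|_T$ we have $\xi^e=0$, so $(nC\xi+H)^e<n^e$ for large $n$. By Bézout's inequality, a point $z\in Y_P|_T$ is not isolated in the base locus of (5.1) restricted to $\mathbb P_P|_T$. A curve through $z$ in this base locus lies in $\Sigma$. This gives (b).

Suppose the theorem false. Semiampleness in characteristic $p$ depends only on the reduced structure, so there is a minimal reduced closed subscheme $T$ on which $P$ is not semiample. By [Ke, Theorem 0.2], a nef line bundle is semiample if it is so on the closure of the union of the subvarieties where it is not big. Hence $P$ is not big on any component $T_i$ of $T$.

By (b) and the uncountability of $k$, some irreducible family of complete curves in $Y_P|_{T_i}$ dominates $T_i$. After flattening and altering its base, we get a normal projective $T_i'$ surjecting onto $T_i$, and an equidimensional morphism $T_i'\to U_i$ to a smooth variety. Its fibers are connected curves, the general one is not contracted in $T_i$, and $P$ is trivial on the generic one.

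Since $P$ is nef, Zariski's lemma shows that a multiple of $P|_{T_i'}$ comes from $U_i$. The inverse image of a hyperplane section of $T_i$ surjects onto $U_i$, and $P$ is semiample on it by the minimality of $T$. As $U_i$ is normal, it follows that $P$ is semiample on $T'=\coprod T_i'$.

Let $Y'\to Y''$ be the map from the total space of $-P$ over $T'$ to that over $T$. The map from $Y'$ to
$$Q=\operatorname{Spec}\bigoplus_{j\ge0}H^0(T',jP)$$
is proper with connected fibers. The image of $Y'\times_{Y''}Y'$ in $Q\times Q$ is a closed relation, finite over both factors.

The equivalence relation which it generates has finite classes. Indeed, the finitely many vertices of $Q$ are related only to each other. By (a), the inverse image in $Y'$ of any other class lies in a complete subset, whose image in the affine scheme $Q$ is finite.

The points whose class is reached in at most $n$ steps form an increasing sequence of constructible subsets covering $Q(k)$. Since $k$ is uncountable, one of them is $Q(k)$. So we have a finite equivalence relation, and it has a finite geometric quotient by [Ko1, Theorem 6]. In other words, the coordinate ring of $Q$ is finite over the ring of invariants.

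The latter ring is graded. Hence, for some $j>0$, the invariant sections of $jP$ have no common zero on $T'$. Their two pull-backs to $(T'\times_TT')_{\rm red}$ agree, so suitable $p$-powers of them descend to $T$ [BS, Theorem 4.1]. Thus $P|_T$ is semiample, a contradiction. Q.E.D.

**5.3. Finite Generation Theorem.** *Under (1.1), let $L$ be a good Cartier divisor such that $L/r-(K_X+B)$ is nef for some rational $r>0$. Then $R=\bigoplus_{j\ge0}H^0(X,jL)$ is finitely generated over the base ring.*

*Proof.* We first show that $R_\eta$ is finitely generated. This follows from (1.2) unless $L$ is big. If $L$ is big and $\eta$ has characteristic 0, it follows from [BCHM].

In the remaining case, extend the field of $\eta$ to an uncountable algebraically closed field $k$, and apply (5.2) to the constant family over $k[[\pi]]$ defined by a component $X_k$ of the fiber. Let $S$ be a component of $\tilde X_k$ dominating $X_k$. We have inclusions of section rings
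$$R(X_k,L)\subset R(S,P)\subset R(S,L).$$
The middle ring is finitely generated, and the last is integral over the first. So the first is finitely generated.

Now let $\Delta=\operatorname{Spec}V$. By (4.3) and the finite generation of $R_\eta$, the divisor $P$ is semiample on the generic fiber. By (5.2), it is semiample on the closed fiber. A line bundle on a proper $V$-scheme with these two properties is semiample [W, Theorem 1.2]. Hence $P_1$ is semiample, and $R$ is finitely generated.

For general $\Delta$, replace $L$ by a multiple so that $R_\eta$ is generated in degree 1, and take the normalized blow-up of the base ideal of $|L|$. Over the open subset of $\Delta$ where the fixed part has no vertical component, $R$ is the section ring of the free part. At each of the finitely many other points, we make a faithfully flat base change of the local ring to a ring $V$ as in (1.1), and apply the previous case to each connected component. Q.E.D.

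## 6. Minimal model theorem

We return to a general $\Delta$, and put $D=K_X+B$.

**6.1. Corollary.** *Let $A_0,\dots,A_m$ be ample $\mathbb Q$-divisors, and suppose that the divisors $L_i=r(D+A_i)$ are Cartier for an integer $r>0$. Then the ring $\bigoplus_{n_i\ge0}H^0(X,\sum n_iL_i)$ is finitely generated.*

*Proof.* By adding a divisor to the list, we may assume that $L_0$ is ample. The ring is the section ring of the tautological divisor $\zeta$ on $X^\sharp=\mathbb P(\bigoplus\mathcal O(L_i))$, and $\zeta$ is big. Let $T_i$ be the coordinate divisors. Then $K_{X^\sharp}+\sum T_i\sim K_X$, and $\zeta/r-D$ is ample. So (5.3) applies to $\zeta$ and the boundary $B+(1-\delta)\sum T_i$ for small $\delta>0$. Q.E.D.

**6.2. Theorem.** *There is a minimal model program for $D$ over $\Delta$ with scaling of an ample $\mathbb R$-divisor, all of whose models are projective and $\mathbb Q$-factorial. If $D$ is not pseudo-effective, it ends with a Mori fiber space. Otherwise its scaling numbers reach or tend to zero.*

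*Proof.* We follow [CL]. Choose ample $\mathbb Q$-divisors $A_1,\dots,A_\rho$ forming a basis of $N^1(X/\Delta)$, and put $D_b=D+\sum b_jA_j$ for $b\in\mathbb R^\rho_{>0}$.

By (6.1), the set where $D_b$ is pseudo-effective has a locally finite decomposition into rational polytopes on which all asymptotic orders of vanishing are affine. The ample model is constant on the relative interior of each polytope, and maps to the ample models of its faces. These are formal consequences of finite generation ([E, §4], [CL]).

Let $X'$ be the model of a polytope of full dimension, and let $b$ be a rational interior point. For any divisor $G$ and small rational $\delta$, the divisor $D_b+\delta G$ is numerically equivalent to some $D_{b'}$ in the same polytope. Both have finitely generated rings by (6.1), and they have the same asymptotic orders because they are big. So both have ample model $X'$. It follows that $X'$ is $\mathbb Q$-factorial and that push-forward gives a surjection $N^1(X/\Delta)\to N^1(X'/\Delta)$. Moreover, the prime divisors contracted by $X\dashrightarrow X'$ are those of positive asymptotic order.

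For very general $b$, the ray $\{\lambda b:\lambda>0\}$ meets no face of codimension at least 2 and crosses the walls transversally. As $\lambda$ decreases from infinity, we obtain models $X=X_0,X_1,\dots$. Asymptotic orders do not decrease, so the maps $X_i\dashrightarrow X_{i+1}$ extract no divisor.

Let $X_i\to Z_i$ be the morphism to the model of the next wall. The wall spans a subspace of codimension at most 1 in $N^1(X/\Delta)$, so $\rho(X_i/Z_i)\le1$. If the morphism is an isomorphism, the model does not change. Otherwise it contracts an extremal ray on which $K_{X_i}+B_i$ is negative.

At a positive pseudo-effective threshold, this contraction is a Mori fiber space. At any other wall, $K_{X_{i+1}}+B_{i+1}$ is ample over $Z_i$, and $X_{i+1}\to Z_i$ contracts no divisor by the negativity lemma. Thus the step is a flip or a divisorial contraction. Q.E.D.

For termination we compare asymptotic orders with log discrepancies. A comparison of this kind also appears in the Kähler setting in [HWa]. We need the following remark.

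Let $w$ be a divisorial valuation on $T\times(\mathbb P^1)^m$ with restriction $v$ to $T$, and let $\partial$ be the toric boundary. For a pair $(T,G)$,
$$a(w,T\times(\mathbb P^1)^m,G+\partial)\ge a(v,T,G),\tag{6.2.1}$$
where the right side is 0 if $v$ is trivial. To see this, pass to a model where $v$ is a multiple of the order along a prime divisor $S$. Over the generic point of $S$, the divisor $S+\partial$ has simple normal crossings.

**6.3. Lemma.** *Let $(T,\mathfrak m)$ be a normal local scheme of dimension $n>0$, essentially of finite type over $\Delta$. Let $G\ge0$ be such that $K_T+G$ is $\mathbb Q$-Cartier. If $a(v,T,G)\ge c\,v(\mathfrak m)$ for all divisorial $v$ over $T$, then $c\le n$.*

*Proof.* This is clear for $n=1$. Let $n>1$ and $c>1$. Choose generators $h_i$ of $\mathfrak m$, adjoin indeterminates $u_i$, localize at the extension of $\mathfrak m$, and put $h=\sum u_ih_i$.

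On a model where $h_1$ generates $\mathfrak m$, the function $h/h_1$ can replace $u_1$ as a coordinate. So (6.2.1) gives $a(w)\ge w(h)+(c-1)w(\mathfrak m)$ for the extended pair. By adjunction [Ko2, §4.1], the hypothesis holds with $c-1$ at a closed point of the normalization of a component of $h=0$. We conclude by induction. Q.E.D.

**6.4. Minimal Model Theorem.** *Let $(X,B)\to\Delta$ satisfy (1.1), with $d$ arbitrary. Assume that $K_X+B$ is either good or not pseudo-effective. Then there is a finite sequence of divisorial contractions and flips for $K_X+B$ over $\Delta$, ending with a $\mathbb Q$-factorial klt pair $(X',B')$, flat and projective over $\Delta$, such that:*

*(a) if $K_X+B$ is good, then $K_{X'}+B'$ is semiample;*

*(b) if $K_X+B$ is not pseudo-effective, then there is a projective contraction $X'\to Z'$ over $\Delta$ with $\dim Z'<\dim X'$ and $\rho(X'/Z')=1$, for which $-(K_{X'}+B')$ is relatively ample.*

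*If $B=0$, then $X'$ is terminal. If moreover $X$ is strictly semistable, then each closed fiber $X'_\delta$ is geometrically reduced and $(X',X'_\delta)$ is dlt.*

*Proof.* Run the program of (6.2). This gives (b). In case (a), by (5.3) we can choose an effective Cartier divisor $L\sim rD$ whose section ring $R$ is generated by $R_1$. Take $A$ and $\Xi$ as in §2.

On a regular scheme, $v(\Xi)\le\mu\,a(v,X,0)$, where $\mu$ is the maximal multiplicity of $\Xi$. Since $B$ has simple normal crossings and coefficients less than 1, there is a constant $c>0$ with
$$v(\Xi)\le c\,a(v,X,B)$$
for all divisorial $v$. Fix a rational $\varepsilon>0$ with $(d+3)rc\varepsilon<1$.

By (6.2), some $X_i$ is the ample model of $D+A'$, where $A'$ and $\varepsilon A-A'$ are ample $\mathbb Q$-divisors. Put
$$e(v)=a(v,X_i,B_i)-a(v,X,B)\ge0.$$
By the negativity lemma, the pull-back of $A'$ to a common model is at most that of its transform on $X_i$. So there is an effective divisor $\mathbb Q$-linearly equivalent to $D+\varepsilon A$ whose order at $v$ is at most $e(v)$. Lemma 2.1 gives
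$$\sigma_v-re(v)\le r\varepsilon v(\Xi).\tag{6.4.1}$$

Let $L_i$ be the transform of $L$, and put $Y_i=\operatorname{Spec}_{X_i}\bigoplus_{j\in\mathbb Z}\mathcal O(jL_i)t^j$. This is a normal scheme of finite type and of dimension $d+2$, and it is a $\mathbb G_m$-torsor over $X_i$ in codimension 1. With the pull-back of $B_i$, it is crepant birational to $(X_i\times\mathbb P^1,B_i+\partial)$.

Suppose that $L_i$ is not semiample. Then $R_1t$ generates a proper ideal $\mathfrak b$ on $Y_i$. By (6.3), there is a divisorial valuation $w$ with $a(w,Y_i,B_i)<(d+3)w(\mathfrak b)$. Its restriction $v$ satisfies $w(\mathfrak b)=\sigma_v-re(v)$. By (6.2.1) and (6.4.1),
$$a(v,X,B)\le a(v,X_i,B_i)<(d+3)\,r\varepsilon\,v(\Xi)\le a(v,X,B).$$
This is absurd. So $L_i$ is semiample, and the program stops at $X_i$.

For the last assertions, discrepancies do not decrease in the program. Since the fibers are numerically trivial, each step is also negative for $K_X+X_\delta$, so the dlt property is preserved. Finally, $X'_\delta$ satisfies $(S_1)$, and it is generically smooth because no divisor is extracted. Q.E.D.

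The hypothesis in (a) is necessary, since the conclusion, restricted to the geometric generic fiber, implies that $K_X+B$ is good.

In characteristic 0, the preprints [O] and [HJL, Theorem 1.1] prove that every projective klt pair with pseudo-effective log canonical divisor has a good minimal model. For $d\le3$ this is classical. With this input, (6.4) covers all cases in mixed characteristic.

**6.5. Corollary.** *Let $\Delta$ be as in (1.1)(1), of generic characteristic 0. Let $X$ be integral, flat and projective over $\Delta$, of any relative dimension. Suppose that $X$ is strictly semistable, or that $X$ is regular and the residue fields of $\Delta$ are perfect. Then finitely many divisorial contractions and flips transform $X$ into a $\mathbb Q$-factorial terminal scheme which either has semiample canonical divisor or is a Mori fiber space.*
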